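\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\Tow}{\mathsf{Tow}}
\newcommand{\tSp}{\mathsf{Sp}}
\newcommand{\tAlg}{\mathsf{Alg}}
\newcommand{\tHom}{\mathsf{Hom}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\gp}{^{\mathrm{gp}}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\Oi}{\Omega^\infty}
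\newcommand{\Si}{\Sigma^\infty}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{Structured ring spectra in homotopy type theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that $A_\infty$- and $E_\infty$-ring spectra can be defined in ordinary homotopy type theory, with no strict equality and no classical axioms.
  More generally, for every explicitly given colored simplicial operad there is a closed type that classifies its algebras in spectra in every Grothendieck $\infty$-topos.
  The algebras are built by iterated gluing, and we show that the gluing maps can be traded for $k$-invariants over a fixed tower of acyclic spaces.
  The resulting recursion involves no hierarchy of coherence conditions.
\end{abstract}

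\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

A diagram on a Reedy category can be built one object at a time.
In~\cite{reedy}, Shulman isolated the operation performed at each step, called \emph{bigluing}, and recovered Reedy categories and several generalizations by iterating it.
In the one-sided case, a step consists of a new object $M$ and a map $LA\to M$, where the \emph{latching object} $LA$ is computed from the diagram $A$ built so far.
He also proposed carrying out this iteration internally, in other kinds of category theory.

One would particularly like to carry it out in homotopy type theory (HoTT)~\cite{book}, but here it meets a well-known obstacle.
Any one step can be written down.
To write the $s^{\mathrm{th}}$ step as a function of a variable $s$, however, one must compute $LA$, and this seems to require coherence data for $A$ whose dimension grows with $s$.
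The best-known instance is the problem of semisimplicial types, raised by Voevodsky and others; see~\cite{buchholtz,altenkirch}.
The same obstacle stands in the way of higher algebra.
HoTT has spectra~\cite{vandoorn} and higher groups~\cite{bdr}, but to our knowledge it has had no definition of an $A_\infty$-ring, an $E_\infty$-ring, or even a simplicial spectrum.
The usual response has been to extend the theory, by a strict equality~\cite{twolevel}, by displayed types~\cite{dtt}, or by a directed interval~\cite{rs,gwb}.

In this paper we show that no extension is needed to define algebraic structures on spectra.
For any explicitly given colored simplicial operad $\cO$, we construct a closed type $\tAlg_\cO$ with the following properties (Theorem~\ref{thm:main}).
\begin{itemize}
\item In every Grothendieck $\infty$-topos, it is interpreted by the moduli object of homotopy coherent $\cO$-algebras in spectra.
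\item The underlying spectra of an algebra, and the type of coherent homomorphisms between two algebras, are also given by closed terms.
\end{itemize}
This covers $E_n$-rings for $1\le n\le\infty$, as well as simplicial and semisimplicial spectra.
The topos need not be hypercomplete or satisfy any form of choice.
Our criterion of correctness is semantic: the definition is written in HoTT, while the proof that it has the intended meaning takes place in ordinary mathematics.

The core of the definition is short.
Suppose given a type $\Theta$ with a family of prespectra $T_v$, and a tower of types with $B_0=1$ and $B_{s+1}=\sum_{b:B_s}\sum_{v:\Theta}E_s(b,v)$, where each $E_s(b,v)$ is pointed.
We define types $\Tow_s$, and families $X_a:B_s\to\U$ for $a:\Tow_s$, by starting from unit types and setting
\begin{equation}\label{eq:tow}
\begin{aligned}
  \Tow_{s+1} &= \sum_{a:\Tow_s}\ \sum_{M:\tSp_{\ge1}}\ \prod_{b:B_s}\prod_{x:X_a(b)}\prod_{v:\Theta}
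     \Big(E_s(b,v)\to_* \Oi(T_v\otimes\Sigma M)\Big),\\
  X_{(a,M,\kappa)}(b,v,e) &= \sum_{x:X_a(b)} \big(\kappa(b,x,v)(e)=*\big).
\end{aligned}
\end{equation}
This describes a tower of principal fibrations with $k$-invariants $\kappa$, and it is an ordinary recursion.
It mentions no multiplication and no associativity.
Nevertheless, for a suitable choice of $\Theta$, $T$, and $B_s$, the $E_\infty$-rings are exactly the infinite towers satisfying a certain proposition.

The reason is that, in a stable setting, operations can be turned into automorphisms.
A free algebra $W$ has automorphisms such as $x\mapsto x+yz$, and their action on the space of maps $W\to A$ remembers the multiplication of $A$.
A group action is just a family of types over a classifying space, so type theory supplies all of its coherences.
The spaces $B_s$ are variants of these classifying spaces, and $X_a$ is the family of spaces of maps $W\to A$.
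What must be proved is that nothing is lost or gained by using only automorphisms.
We show that the latching object $LA$, which is by definition a colimit over an $\infty$-category, is also the colimit of $LW$ over an $\infty$-\emph{groupoid} of ``generic presentations'' $W\to A$.

Two classical ideas enter the proof.
The first is Waldhausen's stable $K$-theory~\cite{wald78}, which is the twisted homology of the fiber of $\BGL\to\BGL^+$.
This fiber, for the sphere spectrum, is our $\Theta$.
Theorem~\ref{thm:linear} is a relative of the computations of stable $K$-theory by Dundas and McCarthy~\cite{dm}, Betley~\cite{betley}, and Scorichenko (see~\cite{fp}), although we prove it directly.
The second is the Kan--Thurston theorem~\cite{kt}, which lets us write down the fixed spaces $\Theta$ and $B_s$ as types.

\subsection{Outline}

In \S\ref{sec:spectra} we fix conventions about spectra in type theory and in $\infty$-toposes.
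In \S\ref{sec:direct} we reduce algebras over any operad to algebras over a \emph{direct} one, which are obtained by iterated gluing.
We introduce generic presentations in \S\ref{sec:linear} for a single spectrum, and extend them to algebras in \S\ref{sec:presentations}.
In \S\ref{sec:towers} we deduce that~\eqref{eq:tow} classifies algebras, with certain constant spaces as parameters.
We eliminate these parameters in \S\ref{sec:constants}, and assemble the definition in \S\ref{sec:main}.

\subsection{Prerequisites}

We assume familiarity with~\cite{book} and with algebras over $\infty$-operads as in~\cite{ha}.
Operads are symmetric, colored, and simplicial, and may have nullary operations.
Except in \S\ref{sec:constants}, algebras, limits, and colimits are meant in the $\infty$-categorical sense.
As usual in the semantics of universes, we assume enough inaccessible cardinals.

\section{Spectra in type theory and in $\infty$-toposes}
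\label{sec:spectra}

The only higher inductive types we need are pushouts, from which sequential colimits and truncations can be built~\cite{rijke}, and propositional computation rules for them suffice.
By~\cite{shulman19}, this type theory has an interpretation in every Grothendieck $\infty$-topos $\X$.
We call a map \emph{small} if it is classified by the first universe $\U$.
(With propositional rules, closure of $\U$ under pushouts is a proposition, which holds because small maps are closed under pushouts.)
The type $\bN$ is interpreted by the constant sheaf, so we can identify the interpretation of a recursive definition by an ordinary induction.

We say that a closed proposition is \textbf{valid} if it is true in every $\X$.
A sum over a valid proposition has the same interpretation as its summand.
Thus we may assume a valid proposition when making a definition, and sum over it at the end.

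\begin{defn}
  A \textbf{prespectrum} $T$ is a sequence of pointed types $T^k$ with pointed maps $T^k\to\Omega T^{k+1}$.
  It is a \textbf{spectrum} if these are equivalences.
  A spectrum $M$ is \textbf{connected} if each $M^k$ is $k$-connected.
  We write $\tSp$ and $\tSp_{\ge1}$ for the types of spectra and connected spectra in $\U$.
\end{defn}

For a spectrum $M$ we write $\Oi M=M^0$, and $\Sigma M$ for its shift.
If $Y$ is a pointed type, put $M[Y]=\colim_l\Omega^l(Y\wedge M^l)$.
This is functorial in $Y$ and comes with a map $M[Y]\to\Omega M[\Sigma Y]$, so for a prespectrum $T$ we can define
\begin{equation}\label{eq:smash}
  \Oi(T\otimes M)=\colim_k\Omega^kM[T^k].
\end{equation}

Maps from $\Gamma\in\X$ to the interpretation of $\tSp$ are the small objects of the $\infty$-category $\Sp(\X/\Gamma)$ of spectrum objects, and ``connected'' means 1-connective.
We use the following standard facts; see~\cite[\S1.3]{sag}.
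\begin{itemize}
\item $\Sp(\X)$ is presentably symmetric monoidal, and has a $t$-structure compatible with tensor products and filtered colimits.
  Every $R$ is the colimit of its connective covers $\tau_{\ge-n}R$.
\item The functor $\Oi$ preserves filtered colimits and is conservative on connective spectra.
  In particular,~\eqref{eq:smash} has the interpretation its notation suggests.
\item Inverse image functors are symmetric monoidal and $t$-exact, and commute with $\Si_+$ and $\Oi$.
\end{itemize}
We write $\Hom$ for the internal hom of $\Sp(\X)$, and $\Map=\Oi\Hom$.
Spaces and ordinary spectra are regarded as constant objects.

It will be convenient to use type-theoretic notation for constructions in $\X$.
Thus an object $Z$ of $\Sp(\X/Y)$ is a \emph{family} $Z_y$ indexed by $y:Y$, and $\colim_{y:Y}Z_y$ is its image under the left adjoint of pullback.
This operation commutes with colimits, with base change, and with tensoring by spectra that do not depend on $y$.

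\section{Direct operads and iterated gluing}
\label{sec:direct}

The following is an operadic version of a direct category.

\begin{defn}
  A \textbf{direct operad} is an operad $\D$ with colors $0,1,2,\dots$, together with integer \textbf{weights} $w(s)\ge1$, such that
  \begin{itemize}
  \item $\D(s;s)$ consists of the identity, and
  \item every other nonempty $\D(s_1,\dots,s_r;s)$ has all $s_i<s$ and $\sum_i w(s_i)\le w(s)$.
  \end{itemize}
\end{defn}

Let $\D_s$ be the full suboperad on the colors $<s$, and let $\A_s$ be its $\infty$-category of algebras in $\Sp(\X)$.
Then $\Alg_\D(\Sp(\X))=\lim_s\A_s$.
We normalize the values of an algebra $A$ by writing
\[ A_s=\Sigma^{w(s)}A(s), \]
and call $A$ \textbf{connective} or \textbf{connected} if all the spectra $A_s$ are.

Restriction $\A_{s+1}\to\A_s$ has a left adjoint $i_!$.
We define the \textbf{latching object} of $A\in\A_s$ to be $L_sA=(i_!A)_s$.
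By the formula for operadic Kan extensions~\cite[\S3.1.3]{ha},
\begin{equation}\label{eq:latch}
  L_sA\simeq\colim_{(s_1,\dots,s_r)\to s}\Sigma^{w(s)}A(s_1)\otimes\dots\otimes A(s_r),
\end{equation}
where the colimit is over the $\infty$-category of lists of colors of $\D_s$ equipped with an operation to $s$.
Hence $L_s$ preserves sifted colimits, commutes with inverse images, and takes connective algebras to connective spectra.

The next lemma says that $\A_{s+1}$ is obtained by cogluing along $L_s$, in the terminology of~\cite[\S3]{reedy}.

\begin{lem}\label{thm:glue}
  $\A_{s+1}$ is equivalent to the $\infty$-category of triples $(A,M,\mu)$, where $A\in\A_s$, $M\in\Sp(\X)$, and $\mu:L_sA\to M$.
\end{lem}
\begin{proof}
  We send $A'\in\A_{s+1}$ to its restriction $A$, the spectrum $A'_s$, and the map induced by the counit $i_!A\to A'$.
  Both $\infty$-categories have conservative forgetful functors to $\Sp(\X)^{s+1}$ that preserve sifted colimits and have left adjoints.
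  By~\cite[Corollary 4.7.3.16]{ha}, it suffices to see that our functor preserves free objects.

  The free triple on $Z=(Z_0,\dots,Z_s)$ consists of the free $\D_s$-algebra $A$ on $Z_{<s}$ and the inclusion $L_sA\to L_sA\oplus Z_s$.
  The free $\D_{s+1}$-algebra on $Z$ has the same description, because the identity is the only operation of $\D_{s+1}$ having $s$ as an input.
\end{proof}

Now let $\cO$ be any operad whose colors form a nonempty initial segment of $\bN$, possibly all of it.
We define a direct operad $\D(\cO)$.
Its colors are the pairs $(c,n)$, with $c$ a color of $\cO$ and $n>c$, enumerated in order of $n$ and then $c$.
The weight of $(c,n)$ is $n$.
Apart from identities, its operations are
\[ \D(\cO)\big((c_1,n_1),\dots,(c_r,n_r);(c,n)\big)=\cO(c_1,\dots,c_r;c)
   \qquad\text{when } n>\textstyle\sum_i n_i. \]
In particular, $\id_c$ gives an operation $(c,n)\to(c,n+1)$.
It acts on an algebra by a \textbf{transition map}
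\[ f_{c,n}:A_{(c,n)}\to\Omega A_{(c,n+1)}. \]

\begin{thm}\label{thm:reduce}
  $\Alg_\cO(\Sp(\X))$ is equivalent to the $\infty$-category of connected $\D(\cO)$-algebras for which every $\Omega\Oi f_{c,n}$ is an equivalence.
  The equivalence sends $R$ to an algebra with $A(c,n)=\tau_{\ge1-n}R(c)$, and commutes with inverse images.
\end{thm}
\begin{proof}
  Let $p:\D(\cO)\to\cO$ be the projection, and $p_!$ the left adjoint of restriction $p^*$.
  Then $(p_!A)(c)$ is a colimit over the $\infty$-category of pairs $(x,o)$, where $x$ is a list of colors of $\D(\cO)$ and $o:p(x)\to c$ is an operation.
  The space of maps from $(x,o)$ to $((c,n),\id_c)$ is the fiber of $\D(\cO)(x;(c,n))\to\cO(p(x);c)$ over $o$.
  This is contractible for large $n$.
  Therefore the sequence $((c,n),\id_c)$ is cofinal, and
  \[ (p_!A)(c)\simeq\colim_nA(c,n). \]

  An algebra is connected when each $A(c,n)$ is $(1-n)$-connective.
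  If $n>\sum_i n_i$, then a tensor product of $(1-n_i)$-connective spectra is $(1-n)$-connective, even when there are no factors.
  So connective covers define a coreflection $\tau$ onto the connected algebras~\cite[Proposition 2.2.1.1]{ha}, and the restriction of $p_!$ to these has the right adjoint $\tau p^*$.

  The counit $\colim_n\tau_{\ge1-n}R(c)\to R(c)$ is an equivalence, so $\tau p^*$ is fully faithful.
  The unit $A(c,n)\to\tau_{\ge1-n}\colim_mA(c,m)$ is an equivalence for all $n$ just when every $A(c,n)\to A(c,n+1)$ is a $(1-n)$-connective cover.
  This says that every $f_{c,n}$ is a 1-connective cover, which is the stated condition.
\end{proof}

\section{Generic presentations of spectra}
\label{sec:linear}

We begin by working with ordinary spaces and spectra.
Let $\F$ be the space of \emph{finite free} spectra, those equivalent to $\bS^{\oplus k}$ for some $k$.
It is an $E_\infty$-monoid under $\oplus$, with components $\BGL_k$.
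Let $\BGL$ be the colimit of these under $F\mapsto F\oplus\bS$.

We recall the group completion theorem.
For an $E_\infty$-monoid $Y$ we have $H_*(Y\gp)\cong H_*(Y)[\pi_0^{-1}]$~\cite{ms}.
If $\pi_0Y=\bN$, then the map from the mapping telescope of the generator to $Y\gp$ is \emph{acyclic}, i.e.\ its fibers have the homology of a point~\cite{rw}.
In particular $\F\gp\simeq\mathbb{Z}\times\BGL^+$.

There are two families of spectra $V$ and $T$ over $\BGL$, given at $F\in\BGL_k$ by
\[ V=F\oplus\bigoplus_{i>k}\bS \qquad\text{and}\qquad T=F^\vee\oplus\bigoplus_{i>k}\bS, \]
and an evident pairing $T\otimes V\to\bS$.
We think of $\Oi(T\otimes C)$ as the space of finitely supported maps $V\to C$.

\begin{defn}
  Let $\Theta$ be the fiber of $\BGL\to\BGL^+$.
  For a connected spectrum $C$ in $\X$, its object of \textbf{generic presentations} is
  \[ P(C)=\sum_{v:\Theta}\Oi(T_v\otimes C). \]
  Over $P(C)$, the pairing induces a tautological map $V\to C$.
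\end{defn}

To compute colimits over $P(C)$ we use an auxiliary monoid.
For ordinary connective spectra $N$ and $C$, let $\F(N,C)$ be the space of triples
\[ F\in\F,\qquad \psi\in\Oi(F\otimes N),\qquad \phi:F\to C. \]
This is an $E_\infty$-monoid under $\oplus$, and $(F,\psi,\phi)\mapsto(F,\phi\psi)$ is an $E_\infty$-map
\[ \F(N,C)\to\F\times\Oi(C\otimes N). \]
Indeed, $\Oi(-\otimes N)$ is symmetric monoidal from spectra under $\oplus$ to spaces under $\times$.
It thus induces a symmetric monoidal functor from pairs $(F,\phi)$ to spaces over the monoid $\Oi(C\otimes N)$, and $\F(N,C)$ is the colimit of this functor.

\begin{lem}\label{thm:gp}
  If $N$ is connective and $C$ is connected, then the induced map $\F(N,C)\gp\to\F\gp\times\Oi(C\otimes N)$ is an equivalence.
\end{lem}
\begin{proof}
  First let $N=0$.
  The maps $(1,0)$ and $(1,1)$ from $\bS\oplus\bS$ to $\bS$ differ by a shear.
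  Tensoring with $\phi$, we obtain a natural equivalence
  \[ (F,\phi)\oplus(F,0)\simeq(F,\phi)\oplus(F,\phi) \]
  between coproduct-preserving endofunctors of the $\infty$-category of finite free spectra over $C$.
  It is therefore a homotopy of $E_\infty$-maps.
  After group completion we can cancel, and find that the identity is homotopic to $(F,\phi)\mapsto(F,0)$.
  Hence the zero section is inverse to $\F(0,C)\gp\to\F\gp$.

  Next let $N=D^\vee$ with $D$ finite free, so that $\psi$ is a map $D\to F$.
  Let $\F'\subseteq\F(N,C)$ consist of the components where $\cofib(\psi)$ is finite free.
  An extension of finite free spectra is finite free, so $\F'$ is an ideal.
  Factorizations of a map $u:D\to C$ correspond, by taking cofibers, to spectra over $\cofib(u)$.
  Thus the fiber of $\F'\to\Map(D,C)$ over $u$ is $\F(0,\cofib u)$, and $\cofib u$ is connected.
  The map
  \[ \F\times\Map(D,C)\to\F',\qquad (F,u)\mapsto(D,\id,u)\oplus(F,0,0) \]
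  is the zero section on each of these fibers.
  By the first case, it becomes a homology isomorphism when we invert $\sigma=(\bS,0,0)$.
  Its composite with the projection back to $\F\times\Map(D,C)$ is translation by $D$, so this projection induces
  \[ H_*(\F')[\sigma^{-1}]\cong H_*\big(\F\gp\times\Map(D,C)\big). \]
  All of $\pi_0\F(N,C)$ acts invertibly on the right-hand side.
  Moreover, the inclusion of the ideal $H_*(\F')$ into $H_*(\F(N,C))$ becomes an isomorphism upon inverting any component of $\F'$.
  So the left-hand side is $H_*(\F(N,C)\gp)$.
  Our map is thus a homology isomorphism between infinite loop spaces, hence an equivalence.

  Finally, both sides preserve sifted colimits in $N$, since group completion does and so does $\Oi$ on connective spectra.
  As the finite free spectra generate all connective spectra under sifted colimits, we are done.
\end{proof}

\begin{thm}\label{thm:linear}
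  For any connected spectrum $C$ in any $\infty$-topos, and any $r\ge0$, the tautological map is an equivalence
  \[ \colim_{P(C)}V^{\otimes r}\simeq C^{\otimes r}. \]
\end{thm}
\begin{proof}
  Suppose first that $C$ is an ordinary spectrum.
  If $N$ is connected, then $\pi_0\F(N,C)=\bN$.
  By Lemma~\ref{thm:gp} and the group completion theorem, the map
  \[ \sum_{v:\BGL}\Oi(V_v\otimes N)\times\Oi(T_v\otimes C)\longrightarrow\BGL^+\times\Oi(C\otimes N) \]
  is acyclic.
  So is its pullback to the basepoint of $\BGL^+$, and therefore
  \[ \colim_{P(C)}\Si_+\Oi(V\otimes N)\simeq\Si_+\Oi(C\otimes N). \]
  Take $N$ to be a sum of $r$ copies of $\Sigma^n\bS$, with $n\ge1$.
  Then $\Si_+\Oi(Z\otimes N)$ has $(\Si\Oi\Sigma^nZ)^{\otimes r}$ as a retract, naturally in $Z$, and
  \[ Z^{\otimes r}\simeq\colim_n(\Sigma^{-n}\Si\Oi\Sigma^nZ)^{\otimes r}. \]
  Applying this to the map $V\to C$ gives the claim.

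  In general, the left-hand side is $\colim_{v:\Theta}\Si_+\Oi(T_v\otimes C)\otimes V_v^{\otimes r}$, which commutes with inverse images.
  So the theorem holds in presheaf $\infty$-toposes, where it can be checked pointwise.
  Any $\X$ is a left exact localization of one of these, and a connected spectrum in $\X$ is the sheafification of the 1-connective cover of its underlying presheaf.
  Hence the theorem holds in $\X$.
\end{proof}

It follows that $C\mapsto\Oi(T\otimes C)$ embeds connected spectra fully faithfully into families of pointed objects over $\Theta$.

\begin{cor}\label{thm:ff}
  If $C$ is connected and $C'$ is any spectrum, then $g\mapsto\Oi(T\otimes g)$ is an equivalence
  \[ \Map(C,C')\simeq\prod_{v:\Theta}\Big(\Oi(T_v\otimes C)\to_*\Oi(T_v\otimes C')\Big). \]
\end{cor}
\begin{proof}
  Put $Y_v=\Si\Oi(T_v\otimes C)$, so that the right-hand side is the underlying object of $\lim_v\Hom(Y_v,T_v\otimes C')$.
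  Comparing Theorem~\ref{thm:linear} for $0$ and for $C$, in the cases $r=0$ and $r=1$, gives
  \[ \colim_vY_v\simeq0\qquad\text{and}\qquad\colim_v(Y_v\otimes V_v)\simeq C. \]

  We claim that the cofiber of $T_v\otimes C'\to\Hom(V_v,C')$ is a constant family.
  Over $\BGL_k$ this map is the sum of an equivalence and the constant map $\bigoplus_{i>k}C'\to\prod_{i>k}C'$.
  The comparison between the resulting cofibers for $k$ and $k+1$ is also constant, being the equivalence that omits one coordinate.
  So the cofiber is pulled back along $\colim_k\BGL_k\to\colim_k{*}\simeq*$, as claimed.
  Call its value $G$.

  Now $\lim_v\Hom(Y_v,G)\simeq\Hom(\colim_vY_v,G)\simeq0$, and so
  \[ \lim_v\Hom(Y_v,T_v\otimes C')\simeq\lim_v\Hom(Y_v\otimes V_v,C')\simeq\Hom(C,C'). \]
  By naturality of the tautological map, this sends $\Oi(T\otimes g)$ back to $g$.
\end{proof}

\section{Generic presentations of algebras}
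\label{sec:presentations}

Fix a direct operad $\D$.
We will present its algebras one color at a time, attaching at each step a generic presentation of whatever is still missing.

\begin{defn}\label{defn:pres}
  For a connected $A\in\A_s$ we define an object $P_s(A)\in\X$, and a family of connective $\D_s$-algebras $W_p$ with maps $W_p\to A$ indexed by $p:P_s(A)$, as follows.
  Let $P_0(A)=1$.
  Given $A'=(A,M,\mu)$ in $\A_{s+1}$ and $p:P_s(A)$, write $\mu_p$ for the composite $L_sW_p\to L_sA\to M$ and $C_p$ for its cofiber, which is connected.
  Put
  \[ P_{s+1}(A')=\sum_{p:P_s(A)}P(C_p). \]
  Over this object we form a pullback $W_s=M\times_{C_p}V$, giving a map of cofiber sequences
  \begin{equation}\label{eq:ext}
  \begin{array}{ccccc}
    L_sW_p & \longrightarrow & W_s & \longrightarrow & V\\
    \| && \downarrow && \downarrow\\
    L_sW_p & \longrightarrow & M & \longrightarrow & C_p.
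  \end{array}
  \end{equation}
  By Lemma~\ref{thm:glue}, the left-hand square extends $W_p\to A$ to a map into $A'$.
\end{defn}

\begin{thm}\label{thm:latch}
  For any connected $A\in\A_s$, the canonical map is an equivalence
  \[ \colim_{p:P_s(A)}L_sW_p\simeq L_sA. \]
\end{thm}
\begin{proof}
  By~\eqref{eq:latch}, it suffices to show that
  \[ \colim_{P_s(A)}W_{s_1}\otimes\dots\otimes W_{s_r}\simeq A_{s_1}\otimes\dots\otimes A_{s_r} \]
  for every list of colors $<s$, including the empty list.
  We induct on $s$, the case $s=0$ being trivial.

  The rows of~\eqref{eq:ext} induce finite filtrations of $W_s^{\otimes q}$ and $M^{\otimes q}$.
  On the layers, the map between them is a sum of maps
  \[ (L_sW_p)^{\otimes(q-i)}\otimes V^{\otimes i}\to(L_sW_p)^{\otimes(q-i)}\otimes C_p^{\otimes i}. \]
  Thus Theorem~\ref{thm:linear}, in the $\infty$-topos $\X/P_s(A)$, gives $\colim_{P(C_p)}W_s^{\otimes q}\simeq M^{\otimes q}$.
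  The factors $W_j$ with $j<s$ depend only on $p$.
  So we may tensor with them, take the colimit over $p$, and apply the inductive hypothesis.
\end{proof}

A map $A\to A''$ of connected algebras induces a map $P_s(A)\to P_s(A'')$, along which $W$ pulls back to $W$.
This follows by induction, because the square formed by $M\to M''$ and $C_p\to C''_p$ is a pushout and hence a pullback.
In particular, everything lies over the presentations of the terminal algebra $0$.
We define
\[ B_s=P_s(0)\qquad\text{and}\qquad E_s(b,v)=\Oi(T_v\otimes\Sigma L_sW_b), \]
so that $B_{s+1}=\sum_{b:B_s}\sum_{v:\Theta}E_s(b,v)$.
Since Definition~\ref{defn:pres} commutes with inverse images, $B_s$ and $E_s$ are \emph{constant}: they are spaces depending only on $\D$.
We write $X_A(b)$ for the fiber of $P_s(A)\to B_s$ over $b$.

\begin{thm}\label{thm:kinv}
  For connected $A\in\A_s$ and connected $M$ there is an equivalence
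  \[ \Map(L_sA,M)\simeq\prod_{b:B_s}\prod_{x:X_A(b)}\prod_{v:\Theta}\Big(E_s(b,v)\to_*\Oi(T_v\otimes\Sigma M)\Big), \]
  natural in $A$ and $M$.
  If $\mu$ corresponds to $\kappa$, then there is a natural equivalence
  \[ X_{(A,M,\mu)}(b,v,e)\simeq\sum_{x:X_A(b)}\big(\kappa(b,x,v)(e)=*\big). \]
\end{thm}
\begin{proof}
  By Theorem~\ref{thm:latch},
  \[ \Map(L_sA,M)\simeq\prod_{b:B_s}\prod_{x:X_A(b)}\Map(\Sigma L_sW_b,\Sigma M). \]
  Since $\Sigma L_sW_b$ is connected, Corollary~\ref{thm:ff} now gives the first claim, with
  \[ \kappa(b,x,v)=\Oi(T_v\otimes\Sigma\mu_{(b,x)}). \]
  For the second, a point of $X_{(A,M,\mu)}(b,v,e)$ consists by definition of a point $x:X_A(b)$ and a lift of $e$ to $\Oi(T_v\otimes C_{(b,x)})$.
  So we apply $\Oi(T_v\otimes-)$ to the fiber sequence $C_{(b,x)}\to\Sigma L_sW_b\to\Sigma M$.
\end{proof}

\section{Towers}
\label{sec:towers}

Neither the operad nor the algebras $W_b$ appear on the right-hand sides of Theorem~\ref{thm:kinv}.
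What remains can be expressed in type theory.

\begin{defn}
  A \textbf{frame} consists of a type $\Theta$, a family $T$ of prespectra over it, types $B_s$ and pointed families $E_s$ over $B_s\times\Theta$ for $s:\bN$, and equivalences $B_0\simeq1$ and $B_{s+1}\simeq\sum_{b,v}E_s(b,v)$.
\end{defn}

Given a frame, the equations~\eqref{eq:tow} define the pair $(\Tow_s,X)$ by recursion on $s$.
We let $\Tow$ be the sequential limit of the projections $\Tow_{s+1}\to\Tow_s$.
A tower $a:\Tow$ thus has components $M_s$ and $\kappa_s$ for every $s$.

Similarly, we define types $\tHom_s(a,a')$ together with maps $X_h:X_a(b)\to X_{a'}(b)$ for $h:\tHom_s(a,a')$.
An element of $\tHom_{s+1}((a,M,\kappa),(a',M',\kappa'))$ consists of $h:\tHom_s(a,a')$, a map of spectra $g:M\to M'$, and, for all $b$, $x$, and $v$, an equality of pointed maps
\[ \Oi(T_v\otimes\Sigma g)\circ\kappa(b,x,v)=\kappa'(b,X_h(x),v). \]
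Its action on $X$ is the induced map of fibers.
We let $\tHom$ be the limit over $s$.

In any $\infty$-topos, the constant objects of \S\S\ref{sec:linear}--\ref{sec:presentations} form a frame, which we call the \textbf{standard frame} of $\D$.

\begin{thm}\label{thm:towers}
  For the standard frame, maps from $\Gamma\in\X$ to the interpretation of $\Tow$ are naturally equivalent to small connected $\D$-algebras in $\Sp(\X/\Gamma)$.
  Under this equivalence $M_s$ is $A_s$, and $\tHom$ is the object of algebra maps.
\end{thm}
\begin{proof}
  We show by induction that $\Tow_s$ classifies small connected $\D_s$-algebras, with $X_a$ corresponding to $X_A$.
  By Lemma~\ref{thm:glue}, the extensions of the universal such algebra $A$ are classified by $\sum_M\Map(L_sA,M)$.
  Theorem~\ref{thm:kinv}, applied in the slice $\infty$-topos over the pairs $(A,M)$, identifies this with the first line of~\eqref{eq:tow}, and the new family $X$ with the second.

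  Likewise, Lemma~\ref{thm:glue} says that a map of extensions consists of $h$, $g$, and a homotopy $g\mu\simeq\mu'\circ L_sh$.
  By the naturality in Theorem~\ref{thm:kinv}, this is an element of $\tHom_{s+1}$.
  Finally, we take limits over $s$.
\end{proof}

To use Theorem~\ref{thm:reduce}, we must also be able to read off the transition maps from a tower.
So let $\D=\D(\cO)$, and consider two colors $j=(c,n)$ and $s=(c,n+1)$.

\begin{defn}
  A \textbf{marking} of a frame consists of
  \begin{itemize}
  \item a point $v_0:\Theta$, which determines points $b_s:B_s$ by $b_{s+1}=(b_s,v_0,*)$;
  \item pointed maps $\iota:\Oi M\to\Oi(T_{v_0}\otimes M)$ and $\rho:\Oi(T_{v_0}\otimes M)\to\Oi M$ for every spectrum $M$; and
  \item an element $\omega_s:\Omega^2E_s(b_s,v_0)$ for every such pair $(j,s)$.
  \end{itemize}
\end{defn}

The standard frame has a \textbf{standard marking}.
Here $v_0$ is the basepoint, over which $T$ and $V$ are countable sums of copies of $\bS$.
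The maps $\iota$ and $\rho$ are the inclusion of, and projection onto, the first summand.
Over the points $b_s$ the top rows of~\eqref{eq:ext} are split, so that $V_{v_0}$ is a summand of $W_j$.
Its first summand and the operation $j\to s$ give a map
\[ \bS\to W_j\to\Omega L_sW. \]
Applying $\iota$, we obtain a point $\omega_s$ of $\Oi(T_{v_0}\otimes\Omega L_sW)=\Omega^2E_s(b_s,v_0)$.

Now let $a$ be a tower for any marked frame.
Because the maps $\kappa_i(b,x,v)$ are pointed, recursion on $s$ gives an equivalence
\begin{equation}\label{eq:coords}
  X_a(b_s)\simeq\prod_{i<s}\Omega\Oi(T_{v_0}\otimes\Sigma M_i).
\end{equation}
For $y:\Oi M_j\simeq\Omega\Oi\Sigma M_j$, let $x(y)$ be the point with $j^{\mathrm{th}}$ coordinate $(\Omega\iota)(y)$ and all other coordinates trivial.
Put
\[ g(y)=\Omega^2\big(\rho\circ\kappa_s(b_s,x(y),v_0)\big)(\omega_s)
   \qquad\text{and}\qquad t_{c,n}(y)=g(y)\cdot g(*)^{-1}. \]
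These lie in $\Omega^2\Oi\Sigma M_s\simeq\Omega\Oi M_s$, so we have defined a pointed map
\[ t_{c,n}:\Oi M_{(c,n)}\to\Omega\Oi M_{(c,n+1)}. \]

\begin{lem}\label{thm:transition}
  For the standard marked frame, $t_{c,n}$ is interpreted by $\Oi f_{c,n}$.
\end{lem}
\begin{proof}
  We work with the universal algebra $A$.
  In the proof of Theorem~\ref{thm:kinv}, a lift of the basepoint $e=*$ is a point of $\Oi(T_v\otimes M)$.
  The corresponding map $V\to M$ is the restriction of $W_s\to M$ along the splitting of~\eqref{eq:ext}.
  Thus the coordinates of $x$ in~\eqref{eq:coords} are the restrictions of the associated map $W\to A$ to the summands $V_{v_0}$.

  For $x=x(y)$, the composite $\bS\to W_j\to A_j$ is therefore $y$.
  Since $W\to A$ is an algebra map, the composite
  \[ \bS\to W_j\to\Omega L_sW\to\Omega L_sA\to\Omega A_s \]
  is $f_{c,n}(y)$.
  By the formula for $\kappa$, we get $g(y)=\rho\iota f_{c,n}(y)=f_{c,n}(y)$.
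  Dividing by the value at the basepoint makes this homotopy pointed.
\end{proof}

\section{Constant spaces as types}
\label{sec:constants}

It remains to write down the standard marked frame in type theory.
This is easier than our original problem, because the frame does not depend on an algebra and can be modeled by countable simplicial sets.

Let us call a construction on sets \textbf{geometric} if it is built from $\bN$ using finite limits, quotients, sums indexed by previously constructed sets, and recursion on $\bN$.
Such a construction can be carried out on the sets of HoTT.
It then takes constant sheaves to the constant sheaf on the classical result, because the constant sheaf functor preserves finite limits and all colimits.
Forming images, sets of lists, and finitary algebraic structures given by generators and relations is geometric.
So is the small object argument for a geometrically given set of maps between finitely presentable objects, provided we attach a cell for every lifting problem.

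\begin{defn}
  An operad is \textbf{explicit} if its colors form a nonempty initial segment of $\bN$, and its simplicial sets of operations and their structure maps are given by a geometric construction.
\end{defn}

For instance, it suffices for these data to be primitive recursive.

To pass from simplicial sets to types, we use a version of Maunder's proof~\cite{maunder} of the Kan--Thurston theorem.

\begin{lem}\label{thm:kt}
  There is a functorial geometric construction assigning to a simplicial set $K$ a span of groupoids, such that the homotopy pushout of their classifying spaces is naturally equivalent to $K$.
\end{lem}
\begin{proof}
  First replace $K$ by the semisimplicial set whose $n$-simplices are those of $K$ paired with sequences $i_0<\dots<i_n$ in $\bN$.
  This operation preserves colimits and monomorphisms, and sends a simplex to the order complex of a directed poset.
  So it does not change the homotopy type.
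  We may thus assume that $K$ is a semisimplicial set in which each simplex has distinct vertices.

  We define a cosemisimplicial groupoid $D^\bullet$, writing $G(K)=\colim_{\Delta^n\to K}D^n$ for the strict colimit.
  Let $D^0$ and $D^1$ be the contractible groupoids on one and two objects.
  For $n\ge2$, obtain $D^n$ from the connected groupoid $G(\partial\Delta^n)$ by enlarging the automorphism group of its first vertex to an acyclic group.
  This can be done geometrically: by~\cite{bdh}, the union of the sequence of embeddings
  \[ \pi\times1\ \subseteq\ \big\langle\,\pi\times\pi,\ s,\ d\ \big|\ (g,1)^s=(1,g),\ (g,1)^d=(g,g)\,\big\rangle\ \subseteq\ \cdots \]
  obtained by iterating the displayed construction is acyclic.
  Thus every $BD^n$ is acyclic, and $G(\partial\Delta^n)\to D^n$ is faithful and injective on objects.

  By Whitehead's theorem on amalgams, a pushout of groupoids along two such functors is a homotopy pushout, and its coprojections are faithful.
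  We induct on the number of simplices of a finite $K$, attaching them one at a time.
  We find that $G(K')\to G(K)$ is faithful for every subcomplex $K'$, and that $BG(K)$ is the homotopy colimit of the spaces $BD^\sigma=BD^{\dim\sigma}$ over the simplices $\sigma$ of $K$.
  The latter statement extends to all $K$ by filtered colimits.

  Our span is
  \[ G(K)\longleftarrow\coprod_\sigma D^\sigma\longrightarrow\coprod_\sigma{*}. \]
  The suspension of $BD^\sigma$ is contractible, so for any space $Y$ the map $Y\to Y^{BD^\sigma}$ is an inclusion of components.
  Taking limits over $\sigma$, we see that $Y^K$ is the union of those components of $Y^{BG(K)}$ whose restriction to every $BD^\sigma$ is null.
  This is also the space of maps from the homotopy pushout to $Y$.
\end{proof}

In HoTT, a groupoid has a classifying 1-type, and we can form pushouts.
So we obtain a term $K\mapsto|K|$ from simplicial sets to types, taking constant simplicial sets to the corresponding constant objects.
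It also takes strict diagrams indexed by any \emph{fixed} finite poset to coherent diagrams of types, compatibly with restriction, since this involves only finitely many coherences.

\begin{thm}\label{thm:constants}
  Let $\cO$ be explicit.
  Under the assumption of a valid proposition, one can define in HoTT a marked frame whose interpretation in every $\infty$-topos is the standard marked frame of $\D(\cO)$.
\end{thm}
\begin{proof}
  A pointed family is a map with a section, and a map into a loop space is a square with two contractible corners.
  The maps $\iota$ are induced by a point of $T_{v_0}^0$.
  The maps $\rho$ are induced by a map of prespectra $T_{v_0}\to S$, where $S$ is any model of $\bS$, once we invert the composite $\Oi M\to\Oi(T_{v_0}\otimes M)\to\Oi(S\otimes M)$.

  So the standard marked frame is described by countably many diagrams of spaces, of finitely many finite shapes, which agree on certain subdiagrams and in which certain comparison maps are equivalences.
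  It suffices to model these diagrams geometrically by strict diagrams of simplicial sets.
  We then apply $|-|$, and take as our valid proposition the assertion that the specified maps are equivalences.
  For the same reason, we may use zigzags of bounded length in place of maps.

  We model spectra by symmetric spectra of simplicial sets~\cite{hss}, with the positive stable model structure.
  Algebras over a simplicial operad then form a model category presenting the $\infty$-category of algebras~\cite{ps}.
  In particular, $L_s$ is computed by the strict functor $i_!$ on cofibrant algebras.
  The generating cofibrations and acyclic cofibrations are explicit maps between finitely presentable objects.
  Hence factorizations, derived smash products, and homotopy pushouts and pullbacks are all functorial and geometric.

  We model a space by a category, and a family over it by a functor sending all morphisms to weak equivalences.
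  If $E$ is such a family of simplicial sets, its total space is modeled by the category of pairs $(b,\ \Delta^m\to E(b))$, by~\cite{thomason}.
  Over this category, the maps $\Delta^m\to E(b)$ model the tautological point of $E$.

  Let $\G_k$ be the category of finite cell spectra equivalent to $\bS^{\oplus k}$ and weak equivalences between them.
  It models $\BGL_k$, as in~\cite[\S2.2]{wald85}.
  It is geometric, since a map of finite cell spectra is a weak equivalence just when there exists a homotopy inverse mapping into a fibrant replacement.
  We replace $\G_k$ by the category whose objects are its arrows $F\to F'$ and whose morphisms are factorizations $F\to F_1\to F_1'\to F'$.
  This has the same homotopy type.
  On it, $F$ and the function spectrum from $F'$ to a fibrant sphere are both covariant, and are naturally paired.
  The Grothendieck construction over $k$ therefore models $\BGL$ with $V$, $T$, and their pairing.
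  The plus construction attaches finitely many cells, since $SL(\mathbb{Z})$ is normally generated by one element.
  The category of simplices of the homotopy fiber then models $\Theta$.
  Its basepoint and the first summand of $T$ give $v_0$, $\iota$, and $\rho$.

  Now suppose $B_s$ is modeled by a category with a functor $W$ to strict $\D_s$-algebras.
  Replacing $W$ cofibrantly, we obtain models of $L_sW$, of $E_s$, and of $B_{s+1}$ with its projection and zero section.
  Over $B_{s+1}$, the tautological point and the pairing give a natural zigzag modeling $\Sigma^{-1}V\to L_sW$.
  Desuspend it $w(s)$ times, and use homotopy pullbacks to turn it into a single natural map into the strict spectrum $(i_!W)(s)$.
  Taking $W(s)$ to be its mapping cone extends $W$ to a functor to strict $\D_{s+1}$-algebras, modeling~\eqref{eq:ext} for $M=0$.
  Over the zero section the zigzag is canonically null, which gives the splittings used to define the points $\omega_s$.
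  This completes the recursion, and every step of it is geometric.
\end{proof}

\section{The type of algebras}
\label{sec:main}

\begin{defn}
  Let $\cO$ be an explicit operad, and take the marked frame of Theorem~\ref{thm:constants}.
  An element of $\tAlg_\cO$ consists of a proof of the valid proposition assumed there, a tower $a:\Tow$, and a proof that every map $\Omega t_{c,n}$ is an equivalence.

  Its \textbf{underlying spectrum} at a color $c$ has $(n-1)^{\mathrm{st}}$ space $\Omega\Oi M_{(c,n)}$ and structure maps $\Omega t_{c,n}$ for $n>c$, the remaining spaces being obtained by looping.
  A \textbf{homomorphism} is an element of $\tHom$ between the towers.
\end{defn}

\begin{thm}\label{thm:main}
  Let $\cO$ be an explicit operad and $\X$ any Grothendieck $\infty$-topos.
  The space of maps from $\Gamma\in\X$ to the interpretation of the closed type $\tAlg_\cO$ is equivalent, naturally in $\Gamma$, to the space of small $\cO$-algebras in $\Sp(\X/\Gamma)$.
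  This equivalence respects underlying spectra, and the type of homomorphisms is interpreted by the object of $\cO$-algebra maps.
\end{thm}
\begin{proof}
  By Theorems~\ref{thm:towers} and~\ref{thm:constants}, $\Tow$ and $\tHom$ classify the small connected $\D(\cO)$-algebras and their maps.
  By Lemma~\ref{thm:transition}, $\tAlg_\cO$ is the subobject where every $\Omega\Oi f_{c,n}$ is an equivalence.
  By Theorem~\ref{thm:reduce}, these are the $\cO$-algebras, with the correct maps.
  For the algebra corresponding to $R$ we have $M_{(c,n)}=\tau_{\ge1}\Sigma^nR(c)$, so that $\Omega\Oi M_{(c,n)}\simeq\Oi\Sigma^{n-1}R(c)$, compatibly with the transition maps.
\end{proof}

\begin{eg}
  The associative and commutative operads are explicit.
  Thus HoTT has types of $A_\infty$-ring spectra and of $E_\infty$-ring spectra, which are unital and need not be connective.
  The combinatorial filtration of the Barratt--Eccles operad~\cite{berger} likewise gives a type of $E_n$-ring spectra for each $n$.
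  Using two colors, we obtain types of rings equipped with a module.
\end{eg}

\begin{eg}
  A category is an operad with only unary operations.
  Thus HoTT has a type of coherent diagrams of spectra on any explicit simplicial category.
  This includes $\Delta\op$ and its subcategory of face maps, giving simplicial and semisimplicial spectra, as well as generalized Reedy categories such as finite pointed sets and the orbit categories of finite groups.
\end{eg}

\begin{rmk}
  Stability is used essentially in the shear of Lemma~\ref{thm:gp}, and in the fact that the fibrations of Theorem~\ref{thm:kinv} are principal.
  Our method therefore does not define semisimplicial \emph{types}.
  We have also not shown that HoTT proves the valid proposition of Theorem~\ref{thm:constants}, or any other theorem about $\tAlg_\cO$.
  The first step towards such an internal theory would be a proof of Theorem~\ref{thm:linear} within type theory.
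\end{rmk}

\end{document}
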